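\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Kc}{\mathcal K}
\newcommand{\tX}{\widetilde X}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The signature of a smoothing of a surface singularity and the range of validity of Durfee's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Durfee conjectured that the Milnor fiber of a smoothing of a normal surface singularity has non-positive signature. This is known for complete intersections, while Wahl found a Gorenstein counterexample of embedding dimension $12$. We determine where the conjecture breaks down for Gorenstein singularities: it holds up to embedding dimension $9$, and it fails in embedding dimension $10$. Without the Gorenstein assumption, we prove it up to embedding dimension $5$.

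We also show that, in any fixed embedding dimension, the counterexamples have bounded Milnor number, geometric genus and multiplicity. The proofs bound the signature by the second moment of a finite set of rational weights attached to a general hyperplane section.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} Let $(X,o)$ be a complex normal surface singularity, of geometric genus $p_g$, multiplicity $\nu$ and embedding dimension $e$. The Milnor fiber of a smoothing of $X$ has an intersection form, with inertia indices $(\mu_+,\mu_0,\mu_-)$. Their sum is the Milnor number $\mu$, and $\sigma=\mu_+-\mu_-$ is the signature of the smoothing. The following was proposed in \cite{Durfee}.

\begin{conjecture}[Durfee]
Every smoothing of a normal surface singularity satisfies $\sigma\leq0$.
\end{conjecture}

Since $\mu_++\mu_0=2p_g$ \cite{Durfee,Steenbrink}, this amounts to $4p_g\leq\mu+\mu_0$. It is often called the weak conjecture. The strong one, $6p_g\leq\mu$, was only stated for complete intersections, and it fails in higher codimension \cite{KeN}. We refer to \cite{LYZ} for recent work on the strong conjecture for hypersurfaces.

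\subsection{} Wahl \cite[p.~240]{Wahl} found a smoothing with $\sigma=1$ of a minimally elliptic singularity with $e=12$, so some hypothesis is needed even in the Gorenstein case. Koll\'ar and N\'emethi \cite{KN} proved the conjecture for hypersurfaces, and for Gorenstein singularities whose resolution has unimodular intersection form. Enokizono \cite{Enokizono} then proved it for all complete intersections. Beyond these classes, it remained to understand what governs the sign of the signature, a problem emphasized in \cite{KN}. To our knowledge, the conjecture was open even for singularities in $\C^4$.

\subsection{} Our main result gives the exact range of embedding dimensions in the Gorenstein case.

\begin{theoremA}
Durfee's conjecture holds for every smoothing of:
\begin{enumerate}
\item a Gorenstein normal surface singularity with $e\leq9$;
\item an arbitrary normal surface singularity with $e\leq5$.
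\end{enumerate}
The first bound is optimal: there is a Gorenstein singularity with $e=10$ which has a smoothing with $\sigma=1$.
\end{theoremA}

The example is a cusp whose smoothability is classical, see \S\ref{subsec:cusp}. We do not settle the non-Gorenstein cases with $6\leq e\leq9$.

\subsection{} In higher embedding dimension, the conjecture can only fail for singularities with small invariants.

\begin{theoremB}
For every $e$ there are constants $\varepsilon,C>0$ such that every smoothing of a normal surface singularity of embedding dimension $e$ satisfies
\[
\sigma\leq-\varepsilon(\mu+p_g+\nu)+C.
\]
In particular, $\mu$, $p_g$ and $\nu$ are bounded among the counterexamples of embedding dimension $e$.
\end{theoremB}

\subsection{} Both theorems follow from a statement in which no smoothing appears. For a resolution with $r$ exceptional curves and canonical cycle $Z_K$, put
\[
\Sigma=8p_g+Z_K^2+r.
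\]
Every smoothing satisfies $\sigma\leq-\Sigma$, with equality in the Gorenstein case (Proposition \ref{prop:signature}).

\begin{theoremC}
Let $(X,o)$ be a normal surface singularity.
\begin{enumerate}
\item If $X$ is Gorenstein and $e\leq9$, or if $e\leq5$, then $\Sigma\geq0$.
\item In general $\Sigma\geq\varepsilon(p_g+\nu)-C$, where $\varepsilon,C>0$ depend only on $e$.
\end{enumerate}
\end{theoremC}

Koll\'ar and N\'emethi obtained a bound $\Sigma\geq C_1p_g-C_2\nu+C_3$, with $C_1,C_2>0$, for numerically Gorenstein singularities, and they expected one for all normal surface singularities \cite[\S4]{KN}. The second item confirms this, and shows that the multiplicity can be given the favorable sign.

\subsection{} We start as in \cite{KN}, by applying the Riemann--Roch formula to an integral cycle close to $Z_K/2$. The difficulty is the rounding error, which is controlled there by Elkies' theorem in the unimodular case. We instead round $Z_K/2+tM$, where $M$ is the maximal ideal cycle, and average over $t$. This leads to
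\begin{equation}\label{eq:intro}
\Sigma\geq\Big(4\sum_{k=1}^{\nu}\tau_k^2-H\Big)+G.
\end{equation}
The weights $\tau_k$ and the number $H$ are attached to a general hyperplane section. The term $G$ is computed on the resolution, from integrals akin to the Dedekind sums in N\'emethi's work on suspensions \cite{Nemethi}. We prove \eqref{eq:intro} in Section \ref{sec:weights} and $G\geq0$ in Section \ref{sec:graph}.

The embedding dimension enters in Sections \ref{sec:monomials} and \ref{sec:Gorenstein}, where we estimate the bracket by counting monomials. This is reminiscent of the arguments of Zhai \cite{Zhai} and Eliahou \cite{Eliahou} for Wilf's conjecture.

\section{Invariants of normal surface singularities}

In this section, we fix the notation, and we relate $\Sigma$ to signatures and to colengths.

\subsection{} Let $A$ be the local ring of $X$ at the singular point $o$, with maximal ideal $\mathfrak m$ and dualizing module $\omega_X$. Let $\tX\to X$ be a resolution, with canonical class $K$ and reduced exceptional curve $E=\sum_{i=1}^rE_i$. We do not assume that $E$ has normal crossings. The rational cycle $Z_K=\sum a_iE_i$ is defined by $Z_K\cdot E_i=-K\cdot E_i$, and $\Sigma$ does not depend on the resolution.

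If $X$ is Gorenstein, a generator of $\omega_X$ has divisor $-Z_K$, and hence $\Sigma$ is an integer. On the minimal resolution we have $K\cdot E_i\geq0$ and $Z_K\geq0$, with $Z_K=0$ only for Du Val singularities.

\subsection{} The equality in the next statement is classical \cite{Durfee,Wahl,Steenbrink}. The inequality is an instance of the semicontinuity of the volume, and we include the argument.

\begin{proposition}\label{prop:signature}
Every smoothing of $X$ satisfies $\sigma\leq-\Sigma$, with equality if $X$ is Gorenstein.
\end{proposition}

\begin{proof}
By Looijenga's globalization theorem \cite[Appendix]{Looijenga}, the smoothing is induced by a flat projective family $\mathcal Y$ over a disc, which is smooth outside $o\in Y_0$. Let $\pi\colon\widetilde Y\to Y_0$ be the resolution. A smooth projective surface has signature $K^2-8\chi(\Oc)$, and $\chi(\Oc_{Y_t})=\chi(\Oc_{\widetilde Y})+p_g$. By additivity of the signature,
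\[
\sigma=K_{Y_t}^2-K_{\widetilde Y}^2-8p_g-r=K_{Y_t}^2-K_{Y_0}^2-\Sigma,
\]
where we use Mumford's pull-back and intersection numbers on $Y_0$. In the Gorenstein case $K_{Y_t}^2=K_{Y_0}^2$, and we are done.

In general, choose a sufficiently ample divisor $L$ on $\mathcal Y$, and put $D_t=K_{Y_t}+L$. The sheaf $\Oc(D_0)$ is globally generated, so that $\pi^*D_0$ is nef. The restriction to $Y_0$ of the reflexive sheaf $\Oc(n(K_{\mathcal Y}+L))$ is torsion free, and hence embeds in $\Oc(nD_0)$. For large and divisible $n$, Riemann--Roch and semicontinuity give
\[
\tfrac12n^2D_t^2+O(n)\leq h^0(Y_t,nD_t)\leq h^0(\widetilde Y,n\pi^*D_0)=\tfrac12n^2D_0^2+O(n).
\]
Since $L^2$ and $K_{Y_t}\cdot L$ are constant, we get $K_{Y_t}^2\leq K_{Y_0}^2$.
\end{proof}

\subsection{} For an integral cycle $Z$, not necessarily effective, put $\chi(Z)=-\frac12Z\cdot(Z-Z_K)$ and
\[
\ell(Z)=\dim A/H^0(\Oc_{\tX}(-Z)),\qquad \ell^*(Z)=\dim\omega_X/H^0(\Oc_{\tX}(K+Z)).
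\]
We have
\begin{equation}\label{eq:RR}
\ell(Z)+h^1(\Oc_{\tX}(-Z))=p_g+\chi(Z).
\end{equation}
Indeed, this holds for $Z=0$, and both sides increase by $\chi(\Oc_{E_i}(-Z))$ when $E_i$ is added to $Z$. The following is a form of the estimate in \cite[\S2]{KN}.

\begin{lemma}\label{lem:colengths}
With $W=2Z-Z_K$, we have $\Sigma\geq8\ell(Z)+8\ell^*(Z)+W^2+r$.
\end{lemma}

\begin{proof}
The quotient defining $\ell^*(Z)$ embeds in $H^1_E(\Oc_{\tX}(K+Z))$, which is dual to $H^1(\Oc_{\tX}(-Z))$. We conclude by \eqref{eq:RR} and the identity $8\chi(Z)=Z_K^2-W^2$.
\end{proof}

\section{The weights of a hyperplane section}\label{sec:weights}

In this section, we define the terms of \eqref{eq:intro} and prove that inequality.

\subsection{}\label{subsec:resolution} From now on, $\tX$ is obtained from the minimal resolution by successively blowing up the base points of $\mathfrak m$. Thus $\mathfrak m\Oc_{\tX}=\Oc_{\tX}(-M)$ for a cycle $M=\sum m_iE_i$. Embed $X$ in $\C^e$, and let $x,y$ be general linear forms. The curve $\Gamma=X\cap\{x=0\}$ is reduced. We have $\operatorname{div}(x)=M+\widetilde\Gamma$, where the strict transform $\widetilde\Gamma$ meets $E$ transversally at $b=-M\cdot E$ smooth points.

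We index the branches of $\Gamma$ by $p$. Let $v_p$ be the valuation of the branch, and let $m_p,a_p$ be the coefficients of $M,Z_K$ along the component which it meets. Then $v_p(y)=m_p=\min v_p(\mathfrak m)$, and $\nu=\sum m_p=-M^2$. Define
\begin{equation}\label{eq:H}
h_p=\frac{a_p+2m_p-1}{2m_p},\qquad H=\sum_pm_ph_p=\frac12(K\cdot M+2\nu-b).
\end{equation}

On the intermediate resolutions, we still write $M$ for the exceptional part of $\operatorname{div}(x)$. Consider one of the blowups, with exceptional curve $E_P$. Let $l\geq1$ and $k\geq1$ be the multiplicities of $\widetilde\Gamma$ and $E$ at its center. Omitting pull-backs, the new divisors are
\begin{equation}\label{eq:blowup}
K'=K+E_P,\quad Z_K'=Z_K-E_P,\quad M'=M+lE_P,\quad E'=E-(k-1)E_P.
\end{equation}
In particular $Z_K+M\geq E$ at each step. It follows that $h_p\geq1/2$ and $\nu\leq2H$.

\subsection{} Let $\Oc$ be the complete local ring of $\Gamma$. Its total ring of fractions is $\Kc=\prod_p\C((y^{1/m_p}))$, a vector space of dimension $\nu$ over $\C((y))$. For $f\in\Kc$, put
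\[
\tau(f)=\max_p\Big(h_p-\frac{v_p(f)}{m_p}\Big).
\]
We say that a basis $(f_k)$ of $\Kc$ is \emph{orthogonal} if $\tau(\sum g_kf_k)=\max(\tau(f_k)-\ord g_k)$ for all $g_k\in\C((y))$. An example is the standard basis, formed by the elements $y^{j/m_p}$ of the factors, for $0\leq j<m_p$.

Let $L\subset\Kc$ be a $\C[[y]]$-lattice. We filter $L/yL$ by the images of the submodules $L_{\leq s}=\{f\in L\mid\tau(f)\leq s\}$. The $\nu$ jumps of this filtration, counted with multiplicity, are the \emph{weights} of $L$. We denote the weights of $\Oc$ by $\tau_1,\ldots,\tau_\nu$.

\begin{lemma}\label{lem:lattice}
A lattice $L$ has an orthogonal basis on which the values of $\tau$ are the weights. Moreover:
\begin{enumerate}
\item Modulo $\Z$, the weights are the numbers $h_p-j/m_p$, for $0\leq j<m_p$.
\item A sublattice has at most as many weights greater than $s$ as $L$ does.
\item If every $h_p$ is replaced by $2h_p$, the sum of the weights increases by $H$.
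\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $L/yL$ adapted to the filtration, and lifts $f_k$ with $\tau(f_k)$ minimal. If they were not orthogonal, there would be a non-trivial sum $\sum c_ky^{j_k}f_k$, with $c_k\in\C$, such that $\tau$ equals some $s$ on each term and is smaller on the sum. Dividing by the least power of $y$ contradicts the choice of the basis.

The number of weights congruent to $s$ is $\dim\Kc_{\leq s}/\Kc_{<s}$, which proves (1). The number of weights greater than $s$ is the minimal number of generators of the $\C[[y]]$-module $L/L_{\leq s}$, which proves (2).

Finally, let $D$ be the matrix expressing $(f_k)$ in the standard basis $(g_l)$. Orthogonality gives $\ord D_{kl}\geq\tau(g_l)-\tau(f_k)$, and similarly for $D^{-1}$. Hence $\sum\tau(f_k)=\sum\tau(g_l)-\ord\det D$. The last term depends only on $L$, and (3) follows.
\end{proof}

\subsection{}\label{subsec:duality} Under the trace pairing, the norm dual to $\tau$ is
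\[
\tau^*(g)=\max_{f\neq0}\big(-\ord\tr(fg)-\tau(f)\big)=\max_p\Big(-h_p-\frac{v_p(g)}{m_p}\Big),
\]
as one sees on the standard basis. The dual of an orthogonal basis is orthogonal for $\tau^*$, with the opposite values. The lattice dual to $\Oc$ is $\omega_\Gamma/dy$, where $\omega_\Gamma$ is the dualizing module of $\Oc$. Its weights for $\tau^*$ are therefore $-\tau_1,\ldots,-\tau_\nu$.

The map $\Omega\mapsto\operatorname{Res}(\Omega/x)$ identifies the completion of $\omega_X/x\omega_X$ with $\omega_\Gamma$. Write the residue as $g\,dy$. If $\Omega$ has a pole of order at most $z_p$ along the component met by the branch $p$, then
\begin{equation}\label{eq:residue}
v_p(g)\geq-z_p-2m_p+1.
\end{equation}
If $X$ is Gorenstein, a generator of $\omega_X$ has residue $g_0\,dy$ with $v_p(g_0)=-2m_ph_p$. In this case $\tau^*(fg_0)=\tau(f)$. Thus both $\Oc$ and $\tau$ are self-dual for the pairing $\tr(ff'g_0)$, and the weights are symmetric about $0$.

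\subsection{} Let $\langle u\rangle=u-\lfloor u\rfloor-1/2$. For real $t$, define
\[
Z_t=\sum_i\Big\lfloor\frac{a_i+1}2+tm_i\Big\rfloor E_i,\qquad
\beta_i(t)=\Big\langle\frac{a_i+1}2+tm_i\Big\rangle,\qquad B_t=\sum_i\beta_i(t)E_i.
\]
Then $Z_{t+1}=Z_t+M$, and $W_t=2Z_t-Z_K$ equals $2tM-2B_t$. Hence
\begin{equation}\label{eq:W}
W_t^2=-4t^2\nu+8t\sum_p\beta_p(t)+4B_t^2,
\end{equation}
where $\beta_p$ refers to the component met by the branch $p$. We put
\[
G=H-\frac23\nu+r+4\int_0^1B_t^2\,dt.
\]

\begin{proposition}\label{prop:average}
We have $\sum\tau_k=0$ and $\Sigma\geq4\sum\tau_k^2-H+G$.
\end{proposition}

\begin{proof}
Take $t$ such that none of the numbers $(a_i+1)/2+tm_i$ and $\tau_k+t$ is an integer, and let $d_k=\lfloor\tau_k+t\rfloor$. The coefficients of $Z_t$ satisfy $|z_p-a_p/2-tm_p|<1/2$. Therefore a section of $\Oc_{\tX}(-Z_t)$ restricts to an element of $\Oc$ with $\tau<1-t$. By \eqref{eq:residue}, a section of $\Oc_{\tX}(K+Z_t)$ has a residue with $\tau^*<1+t$.

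We compute the colengths of these two conditions in orthogonal bases. The exact sequences of multiplication by $x$ then give
\[
\ell(Z_t)\geq\ell(Z_{t-1})+\sum_k\max(d_k,0),\qquad
\ell^*(Z_t)\geq\ell^*(Z_{t+1})+\sum_k\max(-d_k-1,0).
\]
Iterating, we find $\ell(Z_t)+\ell^*(Z_t)\geq\frac12\sum d_k(d_k+1)$. By Lemma \ref{lem:colengths},
\[
\Sigma\geq4\sum_k\big(\tau_k+t-\langle\tau_k+t\rangle\big)^2-\nu+W_t^2+r.
\]
By Lemma \ref{lem:lattice}(1) and the relation $\sum_{j=0}^{m-1}\langle u-j/m\rangle=\langle mu\rangle$, we have $\sum_k\langle\tau_k+t\rangle=\sum_p\beta_p(t)$. Hence the first two terms of \eqref{eq:W} cancel when we expand the square, and we are left with
\[
\Sigma\geq4\sum_k\tau_k^2+8t\sum_k\tau_k-8\sum_k\tau_k\langle\tau_k+t\rangle+4\sum_k\langle\tau_k+t\rangle^2-\nu+4B_t^2+r.
\]
All the terms but the second are periodic in $t$. Letting $t\to\pm\infty$ shows that $\sum\tau_k=0$. It remains to integrate over $[0,1]$, where $\langle u\rangle$ and $\langle u\rangle^2$ have means $0$ and $1/12$.
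\end{proof}

\section{The contribution of the resolution}\label{sec:graph}

In this section, we estimate the term $G$, with no restriction on the embedding dimension.

\subsection{} On $\tX$ and on each intermediate resolution, put
\[
Y=M-E,\qquad Q=(3K-Y-M)\cdot Y,\qquad R=\sum_{i<j,\ m_i\neq m_j}E_i\cdot E_j.
\]
Let $\rho_{ij}=12\int_0^1\beta_i\beta_j\,dt$, so that $\rho_{ii}=1$. By \eqref{eq:H} and by the adjunction formula, respectively,
\begin{align*}
6G&=3K\cdot M+2\nu-3b+6r+2\sum_iE_i^2+4\sum_{i<j}\rho_{ij}E_i\cdot E_j,\\
Q&=3K\cdot M+2\nu-3b+6r+2\sum_iE_i^2-2\sum_{i<j}E_i\cdot E_j-6\sum_ip_a(E_i).
\end{align*}
Here $p_a$ is the arithmetic genus. Thus, on $\tX$,
\begin{equation}\label{eq:G}
6G=Q+6\sum_ip_a(E_i)+2\sum_{i<j}(1+2\rho_{ij})E_i\cdot E_j.
\end{equation}

\begin{proposition}\label{prop:graph}
We have $G\geq0$. If $X$ is Gorenstein and not Du Val, then $G\geq1/3$.
\end{proposition}

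\begin{proof}
Let $\gamma=\gcd(m_i,m_j)^2/(m_im_j)$. The Fourier series of $\langle u\rangle$ shows that, for some angle $\phi$,
\[
\rho_{ij}=\frac{6\gamma}{\pi^2}\sum_{n\geq1}\frac{\cos n\phi}{n^2}\geq-\frac\gamma2.
\]
We have $\gamma\leq1$, and $\gamma\leq1/2$ if $m_i\neq m_j$. Hence all the terms of the two sums in \eqref{eq:G} are non-negative, and $6G\geq Q+R$.

Consider a blowup as in \eqref{eq:blowup}. It changes $Q$ by $(l+k-1)(2l+k-4)\geq k(k-2)$. The new curve has larger multiplicity in $M$ than the curves it meets, and its total intersection number with them is $k$. The intersection numbers among the old curves drop by at most $\binom k2$ in total. Therefore $Q+R$ increases by at least
\[
k(k-2)+k-\binom k2=\binom k2\geq0.
\]
On the minimal resolution, the numbers $K\cdot Y$, $-Y^2$ and $-M\cdot Y$ are non-negative. This proves the first assertion.

For the second, we examine the minimal resolution. If $Y\neq0$ there, then $K\cdot Y-Y^2$ is positive and even, so $Q\geq2$ and $6G\geq2$. We may thus assume that $M=E$. If a singular point of $E$ is a base point, its blowup does not decrease $Q$ and increases $R$ by $k\geq2$, because all the curves through it have $m_i=1$. Again $6G\geq2$.

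In the remaining case, the blowups preserve the arithmetic genera and mutual intersection numbers of the curves of the minimal resolution. Among these, choose $E_i$ with $a_i\geq1$ maximal. If it meets a curve with $a_j=a_i$, then $\rho_{ij}=1$. Otherwise, $M\cdot E_i\leq0$ and adjunction give
\[
2p_a(E_i)-2\geq\sum_{j\neq i}(a_i-1-a_j)E_i\cdot E_j\geq0.
\]
In both cases \eqref{eq:G} yields $6G\geq Q+R+6\geq6$.
\end{proof}

\section{Weights and monomials}\label{sec:monomials}

In this section, we compare $H$ with $\sum\tau_k^2$ for an arbitrary normal surface singularity.

\subsection{}\label{subsec:initial} Fix $c\geq e-2$, write $\Oc/y\Oc=\C[\xi_1,\ldots,\xi_c]/\mathfrak a$ with the $\xi_i$ in the maximal ideal, and choose a monomial order. Let $J_s$ be the ideal of polynomials whose class lies in the image of $\Oc_{\leq s}$. For a monomial $z$, define
\[
\tau(z)=\inf\{s\mid z\in\operatorname{in}(J_s)\}.
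\]
This is finite exactly for the standard monomials, that is, those outside $\operatorname{in}(\mathfrak a)$. Since initial ideals preserve colengths, the finite values are $\tau_1,\ldots,\tau_\nu$. We have
\begin{equation}\label{eq:drop}
\tau(1)=\max_ph_p,\qquad\tau(\xi_iz)\leq\tau(z)-1.
\end{equation}
Let $z=z'z''$ be a standard monomial. Multiplying suitable elements of $J_{\tau(z')}$ and $J_{\tau(z'')}$, we obtain a polynomial with initial monomial $z$, whose class lifts to some $f\in\Oc$ with
\begin{equation}\label{eq:product}
2h_p-\frac{v_p(f)}{m_p}\leq\tau(z')+\tau(z'')\qquad\text{for all }p.
\end{equation}

\subsection{}\label{subsec:urn} We organize the sums over monomials by means of P\'olya's urn. This is the random infinite word in the letters $\xi_i$ for which a given initial word of length $k$, with product $\xi^\alpha$, has probability $(c-1)!\,\alpha!/(k+c-1)!$. The product $z_k$ of the first $k$ letters is uniformly distributed among the
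\[
w_k=\binom{k+c-1}{c-1}
\]
monomials of degree $k$. Thus $\sum_z\psi(z)=\Ex\sum_kw_k\psi(z_k)$ for any finitely supported function $\psi$. Since the letters are exchangeable, the pairs $(z_k,z_k/z_i)$ and $(z_k,z_{k-i})$ have the same law.

We put $\theta_k=\tau(z_k)$. By \eqref{eq:drop}, $\theta_0\geq1/2$ is constant and $\theta_{k+1}\leq\theta_k-1$.

\begin{proposition}\label{prop:general}
If $e\leq5$, then $H\leq4\sum\tau_k^2$. In general, $H\leq2\sum\tau_k^2+C$, where $C$ depends only on $e$.
\end{proposition}

\begin{proof}
Apply \S\ref{subsec:initial} with $2h_p$ in place of $h_p$. By \eqref{eq:product}, the new weight of $z'z''$ is at most $\tau(z')+\tau(z'')$. By Lemma \ref{lem:lattice}(3), the new weights add up to $H$, since the old ones add up to $0$. Splitting each word in the middle, we deduce $H\leq\Ex\Psi$, where
\[
\Psi=\sum_{k=0}^nw_k\big(\theta_{\lfloor k/2\rfloor}+\theta_{\lceil k/2\rceil}-2\theta_k\big)
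\]
and $n$ is the last index with $\theta_n$ finite. It suffices to compare $\Psi$ with $\sum_{k\leq n}w_k\theta_k^2$ for each word.

Let $N_j=\sum_{k\leq j}w_k=\binom{j+c}c$ and $\Delta_j=\theta_j-\theta_{j+1}\geq1$. Then
\[
\Psi=\sum_{j<n}q_j\Delta_j,\qquad q_j=N_{\min(n,2j+1)}+N_{\min(n,2j)}-2N_j.
\]
We have $\sum_{k\leq j}kw_k=\frac c{c+1}jN_j$. Denote by a bar the mean over $0\leq k\leq n$ with weights $w_k$. Both $\theta_k$ and $\theta_k+k$ are non-increasing, so Chebyshev's sum inequality and summation by parts give
\begin{equation}\label{eq:Chebyshev}
\sum_{k\leq n}w_k\theta_k^2\geq\sum_{k\leq n}w_k(\theta_k-\bar\theta)^2\geq\sum_{k\leq n}w_k(\theta_k-\bar\theta)(\bar k-k)=\frac c{c+1}\sum_{j<n}(n-j)N_j\Delta_j.
\end{equation}

For the first assertion we take $c=3$, and we have to check that $q_j\leq3(n-j)N_j$.
\begin{itemize}
\item For $j=0$ we have $N_0=1$ and $q_0=3$.
\item For $j=1$ we have $N_1=4$, and $q_1=12,22$ for $n=2$ and $n\geq3$.
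\item For $j=2$ we have $N_2=10$, and $q_2=20,50,71$ for $n=3$, $n=4$ and $n\geq5$.
\item For $j\geq3$ and $n-j=1,2,3,4$, the bound $N_n/N_j\leq N_{n-j+3}/N_3$ shows that $q_j/N_j$ is at most $3/2,\ 18/5,\ 32/5,\ 10$, respectively.
\item For $n-j\geq5$ we use $N_{2j+1}\leq8N_j$, which gives $q_j\leq14N_j$.
\end{itemize}

For general $c$, we have $N_{2j+1}\leq2^cN_j$, so that $q_j\leq(n-j)N_j$ whenever $n-j\geq2^{c+1}$. If $n-j<2^{c+1}$ and $n$ is large in terms of $c$, then $q_j\leq2(N_n-N_j)\leq N_j$. By \eqref{eq:Chebyshev}, $\Psi\leq2\sum w_k\theta_k^2$ for all large $n$. For each of the remaining $n$, the quadratic polynomial $\Psi-2\sum w_k\theta_k^2$ is bounded above.
\end{proof}

\section{Gorenstein singularities}\label{sec:Gorenstein}

In this section, we assume that $X$ is Gorenstein. Duality allows us to discard the monomials of weight at most $-1/2$, and this improves Proposition \ref{prop:general} as follows.

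\begin{proposition}\label{prop:Gorenstein}
If $X$ is Gorenstein and $e\leq9$, then $4\sum\tau_k^2\geq H-6/5$.
\end{proposition}

We take $c=7$, so that $(w_k)=(1,7,28,84,210,462,924,1716,3003,\ldots)$.

\subsection{} Write $u_+=\max(u,0)$ and $\epsilon(\theta)=\min(2,(1+2\theta)_+)$. For an index $k$ with $\theta_k>-1/2$, define
\[
\kappa_k=\begin{cases}
\epsilon(\theta_k)\theta_0&\text{if }k\leq1,\text{ or }k=2\text{ and }\theta_2\geq\frac12,\\[2pt]
\displaystyle2\int_{-1/2}^{\theta_2}\min(\theta_0,2+2\theta_2-s)\,ds+2\epsilon(\theta_2)(\theta_1-\theta_2-1)&\text{if }k=2\text{ and }\theta_2<\frac12,\\[8pt]
\epsilon(\theta_k)(\theta_{\lfloor k/2\rfloor}+\theta_{\lceil k/2\rceil})+(\frac14-\theta_k^2)_+&\text{if }k\geq3.
\end{cases}
\]
We put $\kappa_k=0$ if $\theta_k\leq-1/2$.

\begin{lemma}\label{lem:half}
We have $H\leq\Ex\sum_kw_k\kappa_k$.
\end{lemma}

\begin{proof}
For $0<u<\theta_0$, consider the branches with $h_p\geq u$. Let $\Kc_u$ be the corresponding factor of $\Kc$, and $\nu_u$ its dimension, so that $H=\int_0^{\theta_0}\nu_u\,du$. Let $\Oc_u$ be the projection of $\Oc$ to $\Kc_u$, and let $n_u(s)$ be the number of its weights greater than $s$.

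By \S\ref{subsec:duality}, the dual of $\Oc_u$ is $\Oc\cap\Kc_u$. This is a sublattice of $\Oc_u$ with the opposite weights. Lemma \ref{lem:lattice}(2), applied in $\Kc_u$, gives $\nu_u\leq n_u(s)+n_u(-s)$ for almost all $s$. Therefore
\[
H\leq2\int_{-1/2}^{1/2}\int_0^{\theta_0}n_u(s)\,du\,ds.
\]

Now $n_u(s)$ is the colength of the image in $\Oc/y\Oc$ of the ideal
\[
\{f\in\Oc\mid h_p-v_p(f)/m_p\leq s\text{ whenever }h_p\geq u\}.
\]
The corresponding initial ideal contains $z$ if $\tau(z)\leq s$. By \eqref{eq:product}, it also contains $z=z'z''$ if $\tau(z')+\tau(z'')-u\leq s$. Hence only the monomials with $\tau(z)>s$ contribute to the inner integral. Each contributes at most $\theta_0$. It also contributes at most $\tau(z')+\tau(z'')-s$ for any factorization with $z',z''\neq1$, this number being positive by \eqref{eq:drop}.

We use the first bound in the first case of the definition of $\kappa_k$. For $k\geq3$ we use the second, splitting the word in the middle. In the remaining case, the smaller of the two bounds is at most
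\[
\min(\theta_0,2+2\tau(z)-s)+\big(\tau(z')-\tau(z)-1\big)+\big(\tau(z'')-\tau(z)-1\big),
\]
since the last two terms are non-negative. We conclude by integrating over $s$ and applying \S\ref{subsec:urn}.
\end{proof}

\subsection{} Define $g(\theta)=8\theta^2$ for $\theta\geq1/2$, $g(\theta)=4\theta^2+\theta$ for $|\theta|<1/2$, and $g(\theta)=0$ otherwise. Since $g(\theta)+g(-\theta)=8\theta^2$ and the weights are symmetric,
\[
4\sum_k\tau_k^2=\sum_kg(\tau_k)=\Ex\sum_kw_kg(\theta_k).
\]
Proposition \ref{prop:Gorenstein} is thus a consequence of Lemma \ref{lem:half} and the following elementary inequality.

\begin{lemma}\label{lem:numerical}
Let $\theta_0\geq1/2$ and $\theta_{k+1}\leq\theta_k-1$ for all $k$, the value $-\infty$ being allowed. Then
\[
\Phi=\sum_kw_k\big(g(\theta_k)-\kappa_k\big)\geq-\frac65.
\]
\end{lemma}

\begin{proof}
Let $n$ be the last index with $\theta_n>-1/2$, and put $\eta=\min(\theta_n,1/2)$ and $T=n+\eta$. Then $\theta_j\geq T-j$ for $j\leq n$, and $g(\theta_n)\geq4\eta^2+\eta$.

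\emph{The cases $n\leq1$.} If $n=0$, then $\Phi=8\theta_0^2-2\theta_0>0$. If $n=1$, then
\[
\Phi\geq8\theta_0^2-(9+14\eta)\theta_0+28\eta^2+7\eta.
\]
This increases with $\theta_0\geq1+\eta$, so $\Phi\geq22\eta^2-1$.

\emph{The case $n=2$.} If $\theta_2\geq1/2$, then $\Phi\geq8\theta_0^2-72\theta_0+126+56\geq20$. Otherwise,
\[
\Phi=8\theta_0^2-16\theta_0+56\theta_1^2+28(4\eta^2+\eta-\kappa_2).
\]
This increases with $\theta_1$, so we may take $\theta_1=1+\eta$. For $\theta_0\geq5/2+2\eta$, the number $\kappa_2$ is independent of $\theta_0$, and $\Phi$ increases with $\theta_0$. We may thus write $\theta_0=2+\zeta$ with $\eta\leq\zeta\leq1/2+2\eta$. Then $\kappa_2=(1+2\eta)\theta_0-(\zeta-\eta)^2$, and
\[
\Phi=(14\eta-4\zeta+1)^2+20\Big(\zeta-\frac1{10}\Big)^2-\frac65.
\]

\emph{The cases $n=3,4$.} For any $n\geq3$ we have
\begin{equation}\label{eq:separate}
\Phi\geq\sum_{j<n}(8w_j\theta_j^2-L_j\theta_j)+w_n\Big(5\eta^2+\eta-\frac14\Big).
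\end{equation}
Here, with $\epsilon_k=\epsilon(T-k)$,
\[
L_0=72,\qquad L_1=\epsilon_3w_3,\qquad L_j=\epsilon_{2j-1}w_{2j-1}+2\epsilon_{2j}w_{2j}+\epsilon_{2j+1}w_{2j+1}\quad(j\geq2).
\]
The term $j=0$ is at least $-162$. For $n=3$ we have $L_1=L_2=84+168\eta$. For $n=4$ we have $L_1=168$, $L_2=588+840\eta$ and $L_3=0$. In both cases $L_j\leq16w_j(T-j)$ for $1\leq j<n$, so these terms are smallest at $\theta_j=T-j$. We obtain, respectively,
\[
\Phi\geq13+84\eta+364\eta^2>0,\qquad\Phi\geq\frac{355}2+350\eta+1162\eta^2>0.
\]

\emph{The cases $n\geq5$.} Let $\Phi_0$ be the right-hand side of \eqref{eq:separate} at $\theta_j=T-j$. Minimizing each term over $\theta_j\geq T-j$ gives
\[
\Phi\geq\Phi_0-\sum_{j<n}D_j,\qquad D_j=\frac{\big(L_j-16w_j(T-j)\big)_+^2}{32w_j}.
\]
We first estimate $\Phi_0$. Since $T\leq2T-k$ for $k\leq2$,
\[
\Phi_0\geq\sum_{k<n}w_k\big(8(T-k)^2-2(2T-k)\big)+w_n\Big(5\eta^2+\eta-\frac14-(1+2\eta)(n+2\eta)\Big).
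\]
The sums $\sum_{k<n}w_k(n-k)^i$ for $i=0,1,2$ are $w_n$ times $n/7$, $n(n+7)/56$ and $n(n+7)(2n+7)/504$. Hence
\[
\frac{\Phi_0}{w_n}\geq\frac{8n^3+3n^2-119n-63}{252}+\frac{2n^2-4n-7}7\eta+\frac{8n+7}7\eta^2.
\]
The last two terms add up to at least $-n(n-2)^2/56$, so that
\begin{equation}\label{eq:baseline}
\Phi_0\geq\frac{7n^3+42n^2-274n-126}{504}\,w_n.
\end{equation}

We turn to the $D_j$. Clearly $D_0=D_1=0$, and $D_j=0$ if $2j-1>n$. For $j\geq2$ put
\[
\lambda_j=\frac{w_{2j-1}+2w_{2j}+w_{2j+1}}{8w_j}=\frac{(2j+3)(2j+5)}{(j+4)(j+5)(j+6)}\Big(8j+4+\frac{15}{j+3}\Big).
\]
We have $\lambda_2=69/16$, $\lambda_3<6$, and $\lambda_j\leq3j/2+2$ in general. To see the latter, bound the last factor by $8j+8$. The claim then reduces to $3j^4-15j^3-38j^2+160j+240\geq0$. This is clear for $j\geq7$, and the values for $j=2,\ldots,6$ are $336,216,80,90,480$.

If $2j-1=n$, then $j\geq3$ and $L_j\leq4\lambda_jw_j\leq16w_j(j-3/2)$, so that $D_j=0$. Suppose now that $2\leq j\leq n/2$. As a function of $T\geq2j-1/2$, the quantity $L_j-16w_j(T-j)$ increases up to $T=2j+3/2$ and decreases afterwards, because $w_{2j}\geq4w_j$ and $w_{2j+1}\geq8w_j$. Therefore
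\[
D_j\leq8w_j\Big(\lambda_j-j-\frac32\Big)_+^2\leq2(j+1)^2w_j.
\]
In particular $D_2\leq148$ and $D_3\leq1512$. By \eqref{eq:baseline}, $\Phi_0\geq393$ for $n=5$ and $\Phi_0\geq2299$ for $n=6,7$, which settles these cases.

For $n\geq8$, let $J=\lfloor n/2\rfloor$. Then $w_n\geq w_{2J}\geq14w_J$ and $\sum_{j\leq J}w_j=(J+7)w_J/7$. We conclude that
\[
\sum_jD_j\leq\frac{(n+2)^2(n+14)}{392}\,w_n\leq\frac{n^3}{72}\,w_n\leq\Phi_0.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}

In this section, we combine the preceding estimates and describe the example in embedding dimension $10$.

\subsection{Proof of Theorem C} If $e\leq5$, Propositions \ref{prop:average}, \ref{prop:graph} and \ref{prop:general} give $\Sigma\geq0$. Suppose that $X$ is Gorenstein and $e\leq9$. If it is Du Val, then $\Sigma=r>0$ on the minimal resolution. Otherwise, Propositions \ref{prop:average}, \ref{prop:graph} and \ref{prop:Gorenstein} give
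\[
\Sigma\geq-\frac65+\frac13>-1.
\]
Since $\Sigma$ is an integer, the first item follows.

For the second item, Propositions \ref{prop:average}, \ref{prop:graph} and \ref{prop:general} give
\begin{equation}\label{eq:Hbound}
\nu/2\leq H\leq\Sigma+2C.
\end{equation}
It remains to bound $p_g$. By \eqref{eq:W} and $G\geq0$,
\[
\int_1^2(W_t^2+r)\,dt\geq-\frac{28}3\nu-6\nu+\frac23\nu-H\geq-31H.
\]
By Lemma \ref{lem:colengths}, there is thus $t\in[1,2]$ with $8\ell(Z_t)\leq\Sigma+31H$. Let $I=H^0(\Oc_{\tX}(-Z_t))$, and let $I_0=H^0(\Oc(-\lfloor Z_K\rfloor))$ be computed on the minimal resolution. Since $2Z_t\geq Z_K$, we have $I^2\subset I_0$. De Fernex's inequality $\dim A/I^2\leq2^e\dim A/I$ \cite[Appendix]{KN} then gives
\[
\dim A/I_0\leq2^{e-3}(\Sigma+31H).
\]

On the other hand, $H^1(\Oc(-\lfloor Z_K\rfloor))=0$ by Sakai's local vanishing theorem \cite[Theorem 2.2]{Sakai}. Let $D=Z_K-\lfloor Z_K\rfloor$, still on the minimal resolution. By \eqref{eq:RR},
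\[
\dim A/I_0=p_g-\tfrac12(D^2+K\cdot D)\geq p_g-\tfrac12(K\cdot M-M^2)\geq p_g-H.
\]
For the last step, note that $K\cdot M-M^2$ does not decrease under the blowups \eqref{eq:blowup}, and that it is at most $2H$ on $\tX$. Thus $p_g\leq H+2^{e-3}(\Sigma+31H)$, and we conclude by \eqref{eq:Hbound}.\qed

\subsection{Proof of Theorem B} Combine Theorem C with $\sigma\leq-\Sigma$ and with the inequality $\mu=4p_g-\sigma-\mu_0\leq4p_g-\sigma$.\qed

\subsection{Proof of Theorem A}\label{subsec:cusp} The two positive statements follow from Theorem C and Proposition \ref{prop:signature}.

For the example, let $X$ be the cusp whose minimal resolution has for exceptional curve a nodal rational curve $E$ with $E^2=-10$. It is minimally elliptic, hence Gorenstein with $p_g=1$, $Z_K=E$ and $e=10$ \cite{Laufer}. Thus $\Sigma=8-10+1=-1$, and any smoothing has $\sigma=1$.

The smoothings of cusps of small length were studied by Friedman and Miranda \cite{FM}. We verify smoothability by the theorem of Gross, Hacking and Keel \cite{GHK}: a cusp is smoothable if the cycle of its dual cusp is an anticanonical divisor on a smooth rational surface. Here the dual cycle consists of one $(-3)$-curve and nine $(-2)$-curves.

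The minimal resolution of the toric cubic $x_1x_2x_3=x_0^3$ has a boundary cycle with self-intersections $(-1,-2,-2)$, repeated three times. Blow up a node where a $(-1)$-curve meets a $(-2)$-curve. The new boundary has one $(-3)$-curve, six $(-2)$-curves and three $(-1)$-curves. Blowing up a general point on each of the last three produces the required anticanonical cycle.\qed

\end{document}
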